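\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}

\title[Blowup profile with measurable coefficients]{The logarithmic blowup profile for the semilinear heat equation with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Blowup solution, blowup profile, measurable coefficients, Harnack inequality, fractals}

\begin{document}

\begin{abstract}
We study the equation
\[
\partial_tu=\operatorname{div}(A(x)\nabla u)+u^p,\qquad p>1,
\]
where $A$ is uniformly elliptic and merely measurable. For the Laplacian, the logarithm in the stable blowup profile is derived from a zero eigenvalue of the Hermite operator, a tool which has no counterpart here. We show that the logarithm is nevertheless present. For every $A$, $p$ and dimension, we construct solutions which blow up at a single point $a$, with
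\[
\frac1{|B(a,r)|}\int_{B(a,r)}u(x,T)^{1-p}\,dx\asymp\frac{r^2}{|\ln r|}\qquad\text{as }r\to0 .
\]
We also prove the sharp refined blowup rate for all solutions of ODE type, and show that each of their blowup points is either logarithmic or flat of a higher power order. The results hold for diffusions with two-sided sub-Gaussian heat kernel bounds, including those on the Sierpi\'nski gasket and carpets.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with nonnegative solutions of
\begin{equation}\label{eq}
\partial_tu=Lu+u^p,\qquad u(0)=u_0,\qquad p>1 .
\end{equation}
Our main example is $L=\operatorname{div}(A(x)\nabla)$ on $\R^N$, where $A$ is symmetric and measurable, and $c_0\,\mathrm{Id}\le A\le c_0^{-1}\mathrm{Id}$ for some $c_0>0$. The problem is well posed in the space $BUC$ of bounded uniformly continuous functions. A solution is either global, or its supremum norm tends to infinity at a finite time $T$. In the second case, $a$ is called a blowup point if $u$ is unbounded in every neighborhood of $(a,T)$. We write
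\[
\nu=\frac1{p-1},\qquad U(t)=\Big(\frac{\nu}{T-t}\Big)^{\nu},
\]
so that $U$ is the solution of $U'=U^p$ which blows up at time $T$.

When $L=\Delta$, the behavior near a blowup point is well understood. Single-point blowup goes back to Weissler \cite{W84} and to Friedman and McLeod \cite{FM}, who also proved $u\le CU$ for time-increasing solutions. For subcritical $p$, Giga and Kohn \cite{GK} showed that $u(a,t)\sim U(t)$, and Merle and Zaag \cite{MZ98a,MZ98b} obtained
\begin{equation}\label{refined}
\|u(t)\|_\infty\le\Big(1+\frac C{|\ln(T-t)|}\Big)U(t).
\end{equation}
By the work of Filippas and Kohn \cite{FK}, Herrero and Vel\'azquez \cite{HV} and Vel\'azquez \cite{V}, the convergence to $U$ at a blowup point has either a logarithmic or a power rate. The stable final profile, constructed by Bricmont and Kupiainen \cite{BK} and Merle and Zaag \cite{MZ97}, is
\begin{equation}\label{classical}
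u(x,T)\sim\Big[\frac{(p-1)^2}{8p}\,\frac{|x-a|^2}{|\ln|x-a||}\Big]^{-\frac1{p-1}}\qquad\text{as }x\to a .
\end{equation}

The derivation of \eqref{classical} relies on similarity variables and on the spectrum of $\Delta-\frac12y\cdot\nabla+1$, whose zero eigenvalue produces the logarithm. Later work has simplified the proof (Souplet \cite{S}) and has reached nonlinearities without scale invariance (Chabi and Souplet \cite{CS}, Chabi \cite{C}, Fujishima, Ichiya and Ioku \cite{FII}), but the diffusion there is still the Laplacian. For rough diffusions, the literature is concerned with the alternative between blowup and global existence; see Falconer, Hu and Sun \cite{FHS}, Lenz, Schmidt and Zimmermann \cite{LSZ}, and Meglioli and Punzo \cite{MP}.

For a measurable $A$, the rescaled coefficients need not converge. There is no Giga--Kohn energy and no limiting spectrum, and harmonic functions may be no better than H\"older continuous. It is thus natural to ask whether the logarithm in \eqref{classical} survives. As far as we know, no blowup profile, and no example of single-point blowup, was available for a general $A$. We answer the question positively. To state the result, we set
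\[
V(x)=\nu\,u(x,T)^{1-p},\qquad u(x,T)=\lim_{t\to T}u(x,t),
\]
with $V=0$ at blowup points. The existence of the limit at the other points is part of our statements.

\begin{theorem}[Single-point blowup with a logarithmic profile]\label{T1}
Let $N\ge1$, $p>1$, let $A$ be as above, and let $O\subset\R^N$ be open and nonempty. There are a nonempty open set $\mathcal O\subset BUC$ of positive data and a dense subset $\mathcal O_1\subset\mathcal O$ such that, for $u_0\in\mathcal O_1$, the solution of \eqref{eq} blows up in finite time $T$ at exactly one point $a\in O$. It stays bounded away from $a$, and the following holds.
\begin{itemize}
\item[(i)] (Intermediate profile) For $(x,t)$ close to $(a,T)$,
\[
\frac{u(a,t)}{U(t)}-1\asymp\frac1{|\ln(T-t)|},\qquad u(x,t)\asymp\big(T-t+V(x)\big)^{-\frac1{p-1}} .
\]
\item[(ii)] (Final profile) Put $u^*(r)=(r^2/|\ln r|)^{-\frac1{p-1}}$. For $x$ close to $a$,
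\[
u(x,T)\ge c\,u^*(|x-a|),
\]
and for all small $r$, the ball $B(a,r)$ contains a ball of radius $cr$ on which $u(\cdot,T)\le Cu^*(r)$. If $N=1$, then $u(x,T)\asymp u^*(|x-a|)$.
\end{itemize}
For every $u_0\in\mathcal O$, the blowup set is a nonempty compact subset of $O$, and {\rm(i)} and {\rm(ii)} hold at each of its points.
\end{theorem}

We work in the setting of Section \ref{S2}, where $L$ generates a diffusion on a metric space $(X,d)$ and time scales like $d^\beta$. The operator above corresponds to $\beta=2$. Theorem \ref{T1} holds in that setting, with $u^*(r)=(r^\beta/|\ln r|)^{-\frac1{p-1}}$ and without the assertion for $N=1$. The next two theorems describe a much larger class of solutions.

\begin{theorem}[Refined blowup rate]\label{T2}
There is $\eta>0$, depending only on $L$ and $p$, such that the following are equivalent for a solution which blows up at time $T$:
\begin{itemize}
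\item[(a)] $\limsup_{t\to T}\|u(t)\|_\infty/U(t)\le1+\eta$;
\item[(b)] there are $\theta,\delta\in(0,1)$ such that $\partial_tu\ge\delta u^p$ wherever $u\ge\theta U$, for $t$ close to $T$;
\item[(c)] estimate \eqref{refined} holds for $t$ close to $T$.
\end{itemize}
We then say that $u$ is \emph{of ODE type}. This is the case whenever $u_0\not\equiv0$ lies in the domain of $L$ and $Lu_0+(1-\delta)u_0^p\ge0$ for some $\delta\in(0,1)$.
\end{theorem}

\begin{theorem}[Dichotomy at blowup points]\label{T3}
There is $\lambda>0$, depending only on $L$, with the following property. Let $u$ be of ODE type and let $a$ be a blowup point. For $(x,t)$ close to $(a,T)$,
\begin{equation}\label{always}
u(x,t)\asymp\big(T-t+V(x)\big)^{-\frac1{p-1}},\qquad V(x)\le\frac{C\,d(x,a)^\beta}{|\ln d(x,a)|},
\end{equation}
and exactly one of the following cases occurs.
\begin{itemize}
\item[(L)] $u(a,t)/U(t)-1\asymp1/|\ln(T-t)|$, and for all small $r$, the ball $B(a,r)$ contains a ball of radius $cr$ on which $V\ge c\,r^\beta/|\ln r|$.
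\item[(F)] $|u(a,t)/U(t)-1|\le C(T-t)^\lambda$ and $V(x)\le C\,d(x,a)^{\beta(1+\lambda)}$.
\end{itemize}
\end{theorem}

\begin{remark}[Origin of the logarithm]
The proof shows that the logarithm comes from the invariance under time translation, and not from scaling. The neutral mode is built from $\partial_tu$. All other slowly decaying modes, which may be many for a rough $A$, are controlled by the neutral mode through a sign condition and the Harnack inequality. This use of positivity is borrowed from the quadratic growth estimate for the obstacle problem; see Blank and Hao \cite{BH} for measurable coefficients. The quantity $\partial_tu-\delta u^p$ comes from \cite{FM}. Our main new estimate improves $\delta$ to $1-C/|\ln(T-t)|$ by a martingale argument, with no Liouville theorem and no restriction on $p$.
\end{remark}

\begin{remark}[Scope]
We obtain two-sided bounds rather than equivalents, and we say nothing about solutions which are not of ODE type. For $N\ge2$, the upper bound in Theorem \ref{T1}(ii) is proved on a fixed proportion of each ball. This gives the averaged statement of the abstract, but we do not know whether the bound holds pointwise for $u_0\in\mathcal O_1$. By Lebesgue's density theorem, the points of type (L) form a null set.
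\end{remark}

In the theorems, $c$ and $C$ may depend on the solution and on $a$. In the proofs, they depend only on $p$, on the constants of Section \ref{S2} and on the parameter $K$ of the statement at hand, unless we say otherwise. We write $f\asymp g$ for $cg\le f\le Cg$.

\section{Mathematical framework}\label{S2}

Let $(X,d)$ be a geodesic metric space, not reduced to a point, whose closed balls are compact. Let $\mu$ be a doubling Radon measure on $X$ with $\inf_x\mu(B(x,1))>0$. Fix $\beta\ge2$ and put
\[
\rho(x,y)=d(x,y)^\beta,\qquad G^c_t(x,y)=\frac1{\mu(B(x,t^{1/\beta}))}\exp\Big(-c\Big(\frac{\rho(x,y)}t\Big)^{\frac1{\beta-1}}\Big).
\]
We assume that $L$ is the generator of a conservative, strongly local, regular symmetric Dirichlet form on $L^2(\mu)$, and that $P_t=e^{tL}$ has a continuous kernel satisfying
\begin{equation}\label{HK}
c\,G^C_t(x,y)\le H_t(x,y)\le C\,G^c_t(x,y)\qquad(t>0).
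\end{equation}
This holds with $\beta=2$ for $\operatorname{div}(A\nabla)$ on $\R^N$ \cite{A}, for the Neumann problem in a bounded Lipschitz domain with its inner metric \cite{GS}, and for sub-Laplacians on Carnot groups \cite{VSC}. It holds with $\beta>2$ on the Sierpi\'nski gasket \cite{BP} and carpets \cite{BB}.

We use two known consequences of \eqref{HK}. The first is the parabolic Harnack inequality, with the resulting H\"older continuity of caloric functions (\cite[Theorem 2.15]{BBK}, \cite{BGK}). The second is the bound $|\partial_t^iH_t|\le Ct^{-i}G^c_t$ for $i=1,2$, with a smaller $c$ \cite{D}. Put $\omega_t(x,y)=1+\rho(x,y)/t$. By doubling, there is $\alpha\in(0,1]$ such that, for any fixed $k\ge0$ and $R\ge1$,
\begin{align}
&P_r[\omega_t(x,\cdot)^k]\le C\omega_t(x,\cdot)^k&&\text{if }0\le r\le3t,\label{K1}\\
&\textstyle\int|\partial_rH_r(y,\cdot)|\,\omega_t(x,\cdot)^k\,d\mu\le Ct^{-1}\omega_t(x,y)^k&&\text{if }t/2\le r\le t,\label{K2}\\
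&H_t(y,\cdot)\le C_R\,H_{2t}(x,\cdot)&&\text{if }\rho(x,y)\le Rt,\label{K3}\\
&\textstyle\int|H_t(x,\cdot)-H_t(y,\cdot)|\,\omega_t(x,\cdot)^k\,d\mu\le C(\rho(x,y)/t)^\alpha&&\text{if }\rho(x,y)\le t.\label{K4}
\end{align}
In particular, $P_t$ is a bounded analytic semigroup on $BUC(X)$. We denote by $D(L)$ the domain of its generator. Solutions of \eqref{eq} are classical in $BUC$ for $t>0$, and $u_t=\partial_tu$ is a mild solution of the linearized equation. Both facts hold up to $t=0$ if $u_0\in D(L)$, which we can always arrange by moving the origin of time.

Let $\xi_r$ be the diffusion generated by $L$, started at $x$. For $t<T$ and $0\le r\le t$, put $I_r=\int_0^ru^{p-1}(\xi_{r'},t-r')\,dr'$. By the Feynman--Kac formula,
\[
M_r=e^{I_r}\frac{u(\xi_r,t-r)}{u(x,t)}\qquad\text{and}\qquad e^{pI_r}u_t(\xi_r,t-r)
\]
are bounded continuous martingales, and $M_0=1$. We introduce
\[
h=1-\frac{u_t}{u^p}=-\frac{Lu}{u^p}.
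\]
Since $u_t=u^p+Lu$, every stopping time $\zeta\le t$ satisfies
\begin{equation}\label{FKid}
h(x,t)=1-\E M_\zeta^p+u(x,t)^{-p}\,\E\big[e^{pI_\zeta}(-Lu)(\xi_\zeta,t-\zeta)\big].
\end{equation}
Taking $\zeta=t$ and using $\E M_t^p\ge1$, we recover the principle of \cite{FM}:
\begin{equation}\label{FMp}
\text{if }Lu_0+(1-\delta)u_0^p\ge0\text{ with }\delta>0,\text{ then }u_t\ge\delta u^p\text{ for all }t<T.
\end{equation}

We rescale the amplitude and the time, but not the space. Given $s_0\ge1$, let
\[
\tau=T-t,\qquad s=s_0+\ln\frac T\tau,\qquad w=\frac uU,\qquad q=w-1,\qquad b=q-\tau q_t .
\]
We label times by $t$, $\tau$ or $s$ as convenient, so that $f(\tau)$ means $f(\cdot,T-\tau)$. The derivative of a function of $s$ is written with a prime. Moving the origin of time to $t_0$ and replacing $s_0$ by $s(t_0)$ leaves all these quantities unchanged. Write
\[
g(w)=\nu(w^p-w)=q+Q(q).
\]
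A direct computation gives
\begin{equation}\label{sys}
q_t=Lq+\frac{q+Q(q)}\tau,\qquad b_t=Lb-\frac{Q'(q)(q-b)}\tau,\qquad\tau Lq=-b-Q(q).
\end{equation}
Let us comment on these equations when $0\le w\le2$.

-- \emph{Nonlinear term.} We have $0\le Q(q)\le Cq^2$ and $|Q'(q)|\le C|q|$.

-- \emph{Unstable mode.} For each center $x\in X$, put $Y(x,s)=1-P_\tau w(\tau)(x)$. Then
\begin{equation}\label{Yode}
Y'=-P_\tau g(w)=Y-P_\tau Q(q).
\end{equation}
Since $Y$ is bounded, it follows that
\begin{equation}\label{Yint}
Y(x,s)=\int_s^\infty e^{s-s'}P_{\tau'}Q(q(\tau'))(x)\,ds'\ge0 .
\end{equation}
This sign is Weissler's necessary condition for existence \cite{W81}.

-- \emph{Neutral mode.} The equation for $b$ has no linear reaction term. The average of $b$ replaces the coefficient of the second Hermite polynomial in the classical theory.

-- \emph{Linear bounds.} By \eqref{sys} and Gronwall's lemma, there is $j=j(p)$ such that each of the functions $f=w$, $f=|q|$ and $f=|q|+|b|$ satisfies
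\begin{equation}\label{lin}
f(\tau)\le(\tau'/\tau)^jP_{\tau'-\tau}f(\tau')\qquad(\tau\le\tau'\le T).
\end{equation}
From now on, we fix $\gamma=\nu+1$ and $k=j+\gamma+1$, and we set
\[
\|f\|_{x,\tau}=\sup_{y\in X}\frac{|f(y,\tau)|}{\omega_\tau(x,y)^k}.
\]

\section{The main steps of the proof, with the technical results postponed}\label{S3}

As in \cite{BK,MZ97}, we trap the solution in a shrinking set. Since no explicit profile is available, our set compares $w$ with its own averages, at all centers simultaneously.

\begin{definition}[Shrinking set]
For $K\ge1$, let $\mathcal V_K(s)$ be the set of functions $w$ such that
\[
0\le w\le1+\frac Ks\qquad\text{and}\qquad\|w-1\|_{x,\tau}\le K\Big(1-P_\tau w(x)+\frac1s\Big)\quad\text{for all }x\in X .
\]
We say that $u$ is \emph{$K$-trapped} if $u_0\in D(L)$, $s_0\ge K$ and $w(s)\in\mathcal V_K(s)$ for all $s\ge s_0$.
\end{definition}

The first condition comes from the following estimate, which is proved in Section \ref{S5}.

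\begin{proposition}[Refined bound]\label{P1}
Let $\theta,\delta\in(0,1)$ and $K,s_0\ge1$. Assume that $u_0\in D(L)$, that $h\le1-\delta$ on $\{w\ge\theta\}$, and that
\begin{equation}\label{init}
-Lu_0\le\frac K{s_0}u_0^p+\frac K{s_0^2}U(0)^p .
\end{equation}
Then $h\le C/s$ on $\{w\ge\theta\}$ and $w\le1+C/s$ everywhere, with $C=C(\theta,\delta,K)$.
\end{proposition}

The second condition follows from the first.

\begin{proposition}[Entering the shrinking set]\label{P2}
Assume that $u_0\in D(L)$ and $w\le1+K/s\le2$ for all $s\ge s_0$. There is $K'=K'(K)$ such that $w(s)\in\mathcal V_{K'}(s)$ for all large $s$. If $w(s_0)\in\mathcal V_K(s_0)$, this holds for all $s\ge s_0$.
\end{proposition}

\begin{proof}
Since $g(w)\le C/s$, equation \eqref{Yode} gives $Y(x,s')\le Y(x,s)+C(s-s')/s'$ for $s'\le s$. We also have $P_{\tau'}|q(\tau')|\le Y(\cdot,s')+2K/s'$, and
\begin{equation}\label{ss}
\frac1{s'}\le\frac{1+s-s'}s\qquad(1\le s'\le s).
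\end{equation}
Lemma \ref{A4}(iii) with $f=|q|$ therefore yields
\[
\|q\|_{x,\tau}\le C\Big(Y(x,s)+\frac1s\Big)+Ce^{-(s-s_0)}\|q\|_{x,T}.
\]
As $|q|\le1$, the last term is at most $C/s$ for large $s$. If $w(s_0)\in\mathcal V_K(s_0)$, it is at most $Ce^{-(s-s_0)}(Y(x,s_0)+1/s_0)\le C(Y(x,s)+1/s)$ for every $s\ge s_0$.
\end{proof}

The next two propositions describe the dynamics inside the shrinking set. They are also proved in Section \ref{S5}. The first one attaches to each point the time at which the solution leaves $U$ there, following the classical passage from the intermediate to the final profile \cite{V,Z}.

\begin{proposition}[Passing to the final time]\label{P3}
For each $K$ there is $y_0\in(0,\frac12)$ with the following property. Let $u$ be $K$-trapped, with $s_0$ large in terms of $K$. Put
\[
s_*(x)=\inf\{s\ge s_0:Y(x,s)\ge y_0\}\in[s_0,\infty],\qquad\tau_*(x)=Te^{s_0-s_*(x)} .
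\]
\begin{itemize}
\item[(i)] If $\tau\ge\tau_*(x)$, then $y_0\tau_*(x)\le\tau Y(x,s)\le C(\tau_*(x)+\tau/s^2)$.
\item[(ii)] We have $u(x,t)\le C(\tau+\tau_*(x))^{-\nu}$. If $\tau_*(x)<T$, then also $u(x,t)\ge c(\tau+\tau_*(x))^{-\nu}$.
\item[(iii)] The point $x$ is a blowup point if and only if $\tau_*(x)=0$.
\end{itemize}
\end{proposition}

At a blowup point $a$, we put
\[
m(s)=\|q\|_{a,\tau},\qquad n(s)=\big\||q|+|b|\big\|_{a,\tau},\qquad B(s)=P_\tau b(\tau)(a).
\]
Proposition \ref{P3} and the definition of $\mathcal V_K$ give
\begin{equation}\label{small}
Y(a,s)\le C/s^2,\qquad m(s)\le C/s\qquad(s\ge s_0).
\end{equation}

\begin{proposition}[Dynamics of the neutral mode]\label{P4}
Let $u$ be $K$-trapped, with $s_0$ large in terms of $K$, and let $a$ be a blowup point. Put $\lambda=\alpha/2$. Either $m(s)=O(e^{-\lambda s})$, or, as $s\to\infty$,
\begin{equation}\label{neutral}
B(s)\asymp\frac1s,\qquad|q(a,s)-B(s)|+|P_\tau Y(a)-B(s)|+\sup_{\rho(a,y)\le\tau}|\tau LY(y)-B(s)|=O(s^{-2}).
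\end{equation}
The second case occurs if $|B(s_0)|\ge\kappa\,n(s_0)>0$ for some $\kappa\in(0,1]$, and $s_0$ is large in terms of $K$ and $\kappa$.
\end{proposition}

We now choose data for which the second case occurs at every blowup point. For the Laplacian, large data are known to blow up near their maxima \cite{FI}. The condition below is a nondegeneracy condition on these maxima which involves only $L$.

\begin{proposition}[Choice of initial data]\label{P5}
Let $K\ge1$ and let $\varphi\in D(L)$ satisfy
\begin{equation}\label{data}
\frac1K\le\varphi\le\sup\varphi=1,\qquad|L\varphi|\le K,\qquad L\varphi\le-\frac1K\ \text{ on }\Big\{\varphi\ge1-\frac1K\Big\}.
\end{equation}
If $J$ is large in terms of $K$, the solution with $u_0=J\varphi$ blows up in finite time, satisfies $u_t\ge u^p/2$, and is bounded on $\{\varphi\le1-1/K\}$. It is trapped, and \eqref{neutral} holds at each blowup point.
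\end{proposition}

\begin{proof}
Put $T_0=\nu J^{1-p}$ and $s_0=1/T_0$. Then $h(\cdot,0)\le C/s_0\le\frac12$, and this bound persists by \eqref{FMp}. Integrating it in time and comparing with the ODE gives $T_0\le T\le T_0(1+C/s_0)$. Proposition \ref{P1} gives $w\le1+C/s$.

Let $\Phi=1-\varphi\ge0$. Since $w(s_0)=(T/T_0)^\nu\varphi$ and $|P_r\Phi-\Phi|\le Kr$, we have
\[
q(s_0)=-\Phi+O(1/s_0),\qquad Y(\cdot,s_0)=\Phi+O(1/s_0).
\]
For $r=T+\rho(x,y)=T\omega_T(x,y)$, inequality \eqref{K3} gives
\[
\Phi(y)\le P_r\Phi(y)+Kr\le CP_{2r}\Phi(x)+Kr\le C(\Phi(x)+r).
\]
Hence $w(s_0)\in\mathcal V_C(s_0)$, and $u$ is trapped by Proposition \ref{P2}. Proposition \ref{P3}(i) with $\tau=T$ gives $\tau_*\ge cT$ on $\{\Phi\ge1/K\}$, so $u$ is bounded there.

Let $a$ be a blowup point. By \eqref{small}, both $P_T\Phi(a)$ and $m(s_0)$ are at most $C/s_0$. By \eqref{sys},
\[
b(s_0)=-T(T/T_0)^\nu L\varphi-Q(q(s_0)),
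\]
so $n(s_0)\le C/s_0$. Moreover, \eqref{data} implies $-L\varphi\ge1/K-2K^2\Phi$ everywhere. Therefore
\[
B(s_0)\ge\frac1{Ks_0}-\frac C{s_0^2}\ge c\,n(s_0)>0,
\]
and Proposition \ref{P4} applies.
\end{proof}

\section{The proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{T2}]
Clearly (c) implies (a). Assume (b), and move the origin of time so that (b) holds on $[0,T)$ and $u_0\in D(L)$. Then \eqref{init} holds with $s_0=1$ and some $K$, and Proposition \ref{P1} gives (c).

Assume (a), so that $w\le1+2\eta\le2$ near $T$. At a point where $w\ge1-\eta$, Lemma \ref{A3} and Taylor's formula at the times $t\pm r\tau$ give $|\tau w_t|\le3\eta/r+Cr^{1/2}$. With $r=\eta^{2/3}$, we obtain
\[
u_t/U^p=w+(p-1)\tau w_t\ge1-C\eta^{1/3}\ge w^p/2
\]
if $\eta$ is small. This is (b). The last assertion follows from \eqref{FMp}, which also forces $T<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
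By Theorem \ref{T2} and Proposition \ref{P2}, we can move the origin of time so that $u$ is $K$-trapped for some $K$, with $s_0$ as large as we wish. Note that $s=|\ln\tau|+\text{const}$.

Suppose that $x$ is not a blowup point. The integrand $P_{t-t'}u^p(t')(x)$ in Duhamel's formula is bounded uniformly in $t'<t<T$. Indeed, $u$ is bounded near $x$, while away from $x$ the bound $u^p\le C(T-t')^{-p\nu}$ is compensated by the decay in \eqref{HK}. By dominated convergence, $u(x,T)$ exists.

By \eqref{K1} and \eqref{small},
\begin{equation}\label{Ym}
0\le Y(x,s)\le Cm(s)\,\omega_\tau(a,x)^k\le Cs^{-1}\omega_\tau(a,x)^k .
\end{equation}
Fix $R\ge1$, and let $\rho(a,x)\le R\tau$ with $\tau$ small. Then $Y(x,s')<y_0$ for all $s'\in[s_0,s]$. Indeed, \eqref{Ym} bounds it by $C/s_0$ when $\tau'\ge\rho(a,x)$, and by $C_R/s'$ when $\tau\le\tau'\le R\tau$. Thus $\tau_*(x)\le\tau<T$. Proposition \ref{P3} now gives $V(x)\asymp\tau_*(x)$, the first estimate in \eqref{always}, and
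\begin{equation}\label{VY}
c\,\tau Y(x,s)-C\tau/s^2\le V(x)\le C\tau Y(x,s).
\end{equation}
Choosing $\tau=\rho(a,x)$, we get $V(x)\le C\tau m(s)$. This proves the second estimate in \eqref{always}. It also proves (F) in the first case of Proposition \ref{P4}.

In the second case, $q(a,s)\asymp1/s$ and $P_\tau Y(a)\ge c/s$ for large $s$. By \eqref{Ym} and \eqref{K1}, there is a fixed $R$ such that the region $\rho(a,\cdot)>R\tau$ contributes at most $c/(2s)$ to $P_\tau Y(a)$. So $Y(y,s)\ge c/(2s)$ at some point $y$ with $\rho(a,y)\le R\tau$. Since $Y=-P_\tau q$, estimates \eqref{K4} and \eqref{small} show that $Y\ge c/(4s)$ on a ball with center $y$ and radius $c'\tau^{1/\beta}$. On this ball, \eqref{VY} gives $V\ge c''\tau/s$. Taking $\tau$ to be a small fixed multiple of $r^\beta$ proves (L).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We work on a general space $X$, except in Step 2. The space $C_0(X)$ is the closure of $C_c(X)$ in $BUC$.

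\medskip
\emph{Step 1: The open set.} Choose a ball $O'\ne X$ whose closure lies in $O$, and $\chi\in C_c(O')$ with $0\le\chi\le\max\chi=1$. The function $\Theta(r)=\max P_r\chi$ is locally Lipschitz on $(0,\infty)$, is less than $1$, and tends to $1$ as $r\to0$. Hence there are arbitrarily small $r$ at which $\Theta$ is differentiable and $\Theta'(r)<0$. If $y$ is a maximum point of $P_r\chi$, the nonnegative function $r'\mapsto\Theta(r')-P_{r'}\chi(y)$ vanishes at $r$. Thus $LP_r\chi(y)=\Theta'(r)<0$.

Put $\varphi=(1+P_r\chi)/(1+\Theta(r))$. For small $r$ we have $\varphi\le6/7$ outside $O'$. By compactness, there is $K$ such that every function close to $\varphi$ in $D(L)$, once divided by its supremum, satisfies \eqref{data} and is at most $1-1/K$ outside $O'$. For large $J$, Proposition \ref{P5} therefore applies to all data in a $D(L)$-neighborhood of $J\varphi$.

The solution starting from $J\varphi$ is still in this neighborhood at some small time $t_1>0$. The map $u_0\mapsto u(t_1)$ is continuous from $BUC$ to $D(L)$ near $J\varphi$. We let $\mathcal O$ be a small ball of $BUC$ around $J\varphi$. For $u_0\in\mathcal O$, the solution is bounded outside $O'$, so its blowup set is nonempty and compact. Each blowup point satisfies \eqref{neutral} and is of type (L). This gives (i) and (ii), except for the assertion in dimension one. Moreover, uniformly for $u_0\in\mathcal O$,
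\begin{equation}\label{mono}
u_t\ge u^p/2\ge c,\qquad u\le2^\nu U\qquad(t_1\le t<T).
\end{equation}

\medskip
\emph{Step 2: Dimension one.} In the bi-Lipschitz coordinate $z=\int_a^xdy/A(y)$, we have $Y_{zz}=A\,LY$. By \eqref{neutral}, this is at least $c/(s\tau)$ for $|x-a|\le\sqrt\tau$. Let $|x-a|=\sqrt\tau$, and let $x'$ be the midpoint of $a$ and $x$ in the coordinate $z$. Then
\[
Y(x,s)\ge2Y(x',s)-Y(a,s)+c/s\ge c/s-C/s^2,
\]
and \eqref{VY} gives $V(x)\ge c|x-a|^2/|\ln|x-a||$.

\medskip
\emph{Step 3: The derivative of the blowup time.} If $u_0,\tilde u_0\in\mathcal O$ are at distance $\varepsilon$, then \eqref{mono} gives $\tilde u(t_1)\le u(t_1+C\varepsilon)$ whenever $t_1+C\varepsilon<T$. By comparison and symmetry, $T$ is Lipschitz on $\mathcal O$. A Lipschitz function on an open subset of a separable Banach space is G\^ateaux differentiable on a dense set \cite[Theorem 6.42]{BL}. We apply this on each translate of $C_0(X)$. It shows that the set $\mathcal O_1$ of data at which $T$ has a G\^ateaux derivative $DT$ along $C_0(X)$ is dense in $\mathcal O$.

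Fix $u_0\in\mathcal O_1$ and $f\in C_0(X)$. Let $\mathcal U(t,t')$ be the evolution operator of $L+pu^{p-1}$, and put
\[
\psi(t)=\mathcal U(t,0)f,\qquad\Psi=\psi/u_t .
\]
We claim that
\begin{equation}\label{limit}
\lim_{t\to T}\Psi(a,t)=-DT(f)\qquad\text{at every blowup point }a .
\end{equation}
Let $u^\varepsilon$ be the solution with data $u_0+\varepsilon f$ and blowup time $T^\varepsilon$, and let $\phi(t)=u^\varepsilon(t+T^\varepsilon-T)-u(t)$. At a fixed time $t'\in(t_1,T)$, we have $\phi=\varepsilon(\psi+DT(f)u_t)+o(\varepsilon)$ uniformly in space. By convexity, $\phi$ is a supersolution of the linearized equation. As $u_t(t')\ge c$, it follows that
\[
\varepsilon\big(\psi+DT(f)u_t\big)-o(|\varepsilon|)\,u_t\le\phi\le2^\nu U\qquad\text{on }[t',T).
\]
At $a$ we have $u_t\ge cU^p$. Divide by $u_t(a,t)$, let $t\to T$, and then let $\varepsilon\to0$ from either side. This proves \eqref{limit}.

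\medskip
\emph{Step 4: Uniqueness of the blowup point.} Suppose that $a\ne a'$ are two blowup points. Choose $\chi_1\in C_c(X)$ with values in $[0,1]$, equal to $1$ near $a$ and to $0$ near $a'$. For any $t_2\in(t_1,T)$, we can find $f$ such that
\begin{equation}\label{approx}
\|\Psi(t_2)-\chi_1\|_\infty\le1/8 .
\end{equation}
To see this, let $t_3<t_2$. The $L^2$-adjoint of $\mathcal U(t_3,0)$ is the evolution operator of $L$ plus a bounded potential. Such an operator is injective, by the backward uniqueness theorem \cite{LM}. So $\mathcal U(t_3,0)C_c(X)$ is dense in $L^2$. Next, $\mathcal U(t_2,t_3)$ is bounded from $L^2$ to $L^\infty$ by \eqref{HK}. Finally, for $F=\chi_1u_t(t_2)$, we have $\mathcal U(t_2,t_3)F\to F$ uniformly as $t_3\to t_2$. Since $u_t(t_2)\ge c$, this gives \eqref{approx}.

Now let $t_2$ be close to $T$, and let $t_2\le t'<t$ with $T-t'\le2\tau$. Both $\psi$ and $u_t$ solve the linearized equation. Hence $\Psi(y,t)$ is the average of $\Psi(\cdot,t')$ against a probability measure, namely the kernel of $\mathcal U(t,t')$ weighted by $u_t(\cdot,t')/u_t(y,t)$. By \eqref{mono} and Lemma \ref{A3}, this measure has density at most $C\tau^{-p\nu}H_{t-t'}(y,\cdot)$. By \eqref{HK}, it gives mass at most $C\tau$ to $\{\rho(y,\cdot)>\tau^{1/2}\}$.

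Starting from any $t\in(t_2,T)$, we double $\tau$ repeatedly until we reach $t_2$, the last step being possibly shorter. This expresses $\Psi(y,t)$ as an average of $\Psi(\cdot,t_2)$ against a probability measure which has mass at most $C(T-t_2)$ outside $B(y,C(T-t_2)^{1/(2\beta)})$. The constant $C$ does not depend on $t$, $t_2$ or $f$. If $t_2$ is close enough to $T$, then \eqref{approx} gives $\Psi(a,t)\ge3/4$ and $\Psi(a',t)\le1/4$ for all $t\in(t_2,T)$. This contradicts \eqref{limit}.
\end{proof}

\section{The refined bound and the dynamics in the shrinking set}\label{S5}

This section has three parts, in which we prove Propositions \ref{P1}, \ref{P3} and \ref{P4}.

\medskip
\noindent\textbf{Part 1: Proof of Proposition \ref{P1}.}
In this part, constants also depend on $\theta$ and $\delta$.

\medskip
\emph{Step 1: A bound on $h$ gives a bound on $w$.} Suppose that $h\le\varepsilon$ on $\{w\ge\theta\}$ from time $t$ on, where $0\le\varepsilon<1$. We claim that
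\begin{equation}\label{hw}
w(\cdot,t)\le(1-\varepsilon)^{-\nu}.
\end{equation}
The function $v=\nu u^{1-p}=\tau w^{1-p}$ satisfies $v_t=h-1$. If $w(x,t)>1$, let $t'$ be the first later time at which $w(x,t')=1$, or $t'=T$ if there is none. Then
\[
v(x,t)\ge(T-t')+(1-\varepsilon)(t'-t)\ge(1-\varepsilon)\tau,
\]
which is \eqref{hw}. In particular $w\le\delta^{-\nu}$, and Lemma \ref{A3} applies.

\medskip
\emph{Step 2: A gain of order $h^2$.} Let $w(x,t)\ge\theta$ and $s\ge s_0+2$, so that $t>\tau$. We claim that
\begin{equation}\label{gain}
\E M_\tau^p-1\ge c\,h(x,t)^2 .
\end{equation}
For $r\le\tau$ we have $0\le M_r\le C$ and $0\le I_r\le C$. Put $\sigma^2=\E(M_\tau-1)^2$. Since $\E M_\tau=1$, Taylor's formula gives $\E M_\tau^p-1\asymp\sigma^2$. It remains to show that $|h(x,t)|\le C\sigma$.

Write $v=v(x,t)$, which is comparable to $\tau$. Differentiating $e^{(p-1)I_r}$ in $r$, we find
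\[
e^{(p-1)I_\tau}=1+\frac1v\int_0^\tau M_r^{p-1}\,dr .
\]
Put $\Gamma=(1+\tau/v)^\nu$. We have $|M_r^{p-1}-1|\le C|M_r-1|$ and $\E(M_r-1)^2\le\sigma^2$. Therefore
\begin{equation}\label{near}
\E\big(e^{I_\tau}-\Gamma\big)^2+\E\Big(\frac{u(\xi_\tau,t-\tau)}{u(x,t)}-\frac1\Gamma\Big)^2\le C\sigma^2 .
\end{equation}
Now use \eqref{FKid} with $\zeta=\tau$. By Lemma \ref{A3}, $|Lu(\cdot,t-\tau)|\le Cu(x,t)^p$. So we may replace $e^{pI_\tau}$ by $\Gamma^p$ at the cost of an error $C\sigma$, and we get
\[
|h(x,t)|\le C\sigma+Cu(x,t)^{-p}\,\big|LP_\tau u(\cdot,t-\tau)(x)\big| .
\]
The operator $LP_\tau$ annihilates constants. Apply Lemma \ref{A1} to $u(\cdot,t-\tau)-u(x,t)/\Gamma$ and use \eqref{near}. The last term is then at most $C\sigma/(\tau u(x,t)^{p-1})\le C\sigma$. This proves \eqref{gain}.

\medskip
\emph{Step 3: Induction on time.} We show that $h\le K'/s$ on $\{w\ge\theta\}$, for a large $K'\ge K$. For $s\le s_0+2$, this follows from \eqref{FKid} with $\zeta=t$, together with \eqref{init} and $\E M_t^p\ge1$.

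Let $s\ge s_0+2$, assume the bound up to time $s-\ln2$, and let $w(x,t)\ge\theta$. We may suppose that $K'/s<1-\delta$, since otherwise the hypothesis suffices. Define
\[
\zeta=\inf\{r\in[\tau,t]:w(\xi_r,t-r)\ge\theta\},
\]
with $\zeta=t$ if this set is empty. Let $s'\le s-\ln2$ be the value of $s$ at time $t-\zeta$. We have $w<\theta$ along the path for $\tau<r<\zeta$, and $u^{p-1}=\nu w^{p-1}/\tau$. Hence, with $\gamma_0=\nu(1-\theta^{p-1})>0$,
\begin{equation}\label{decay}
e^{I_\zeta}\frac{U(t-\zeta)}{U(t)}+M_\zeta\le Ce^{-\gamma_0(s-s')}.
\end{equation}
At the stopping point, we bound $-Lu$ by the induction hypothesis, or by \eqref{init} if $\zeta=t$. Then \eqref{FKid} gives
\[
h(x,t)\le1-\E M_\zeta^p+\E\Big[M_\zeta^p\frac{K'}{s'}\Big]+\frac{CK}{s_0^2}e^{-p\gamma_0(s-s_0)}.
\]
By \eqref{ss} and \eqref{decay}, the last term and $\E[M_\zeta^p(K'/s'-K'/s)]$ are both at most $CK'/s^2$. Since $\zeta\ge\tau$, we have $\E M_\zeta^p\ge\E M_\tau^p$. Using \eqref{gain}, we obtain
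\[
h(x,t)\le\frac{K'}s-\Big(1-\frac{K'}s\Big)\big(\E M_\zeta^p-1\big)+\frac{CK'}{s^2}\le\frac{K'}s-c\,h(x,t)^2+\frac{CK'}{s^2},
\]
where $c$ and $C$ do not depend on $K'$. If $h(x,t)>K'/s$, this forces $cK'\le C$, which is false for large $K'$. The induction is complete. Finally, \eqref{hw} with $\varepsilon=\min(1-\delta,K'/s)$ gives $w\le1+C/s$. \qed

\medskip
\noindent\textbf{Part 2: Proof of Proposition \ref{P3}.}
We fix $x$ and omit it from the notation. The constants below are chosen in the order $y_0$, $\varepsilon_0$, $s_0$.

\medskip
\emph{Step 1: Before the time $s_*$.} The definition of $\mathcal V_K$ and \eqref{K1} give $P_\tau Q(q)\le C_1(Y^2+s^{-2})$. By \eqref{Yode},
\[
Y-C_1(Y^2+s^{-2})\le Y'\le Y .
\]
Choose $y_0\le1/(4C_1)$. Item (i) is trivial if $s_*=s_0$, so assume $s_*>s_0$. The inequality $Y'\le Y$ says that $\tau Y$ is nondecreasing in $\tau$, which gives the lower bound in (i).

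On $[s_0,s_*)$ we have $Y'\ge\frac34Y-C_1s^{-2}$. Integrating backward gives $Y(s)\le y_0e^{-\frac34(s_*-s)}+Cs^{-2}$. We insert this in Duhamel's formula for \eqref{Yode} and find
\[
Y(s)\le y_0e^{-(s_*-s)}+C\int_s^{s_*}e^{s-s'}\big(e^{-\frac32(s_*-s')}+(s')^{-2}\big)\,ds'\le Ce^{-(s_*-s)}+Cs^{-2}.
\]
This is the upper bound in (i). The argument also covers $s_*=\infty$.

For $s\le s_*$ we have $\|q\|_{x,\tau}\le K(y_0+1/s_0)$, which we may assume to be small. So $u(x,t)\ge U(t)/2$ for $\tau\ge\tau_*$. For $\tau<\tau_*$, estimate \eqref{K1} gives
\[
u(x,t)\ge P_{\tau_*-\tau}u(\tau_*)(x)\ge\tfrac12U(T-\tau_*).
\]
This proves the lower bound in (ii). The upper bound is clear for $\tau\ge\tau_*$.

\medskip
\emph{Step 2: Transition.} Assume $s_*<\infty$, and put $W=1-Y=P_\tau w(x)$. By \eqref{Yode},
\[
W'\le\frac Cs-c\,P_\tau[w(1-w)_+](x).
\]
Fix $\varepsilon_0\in(0,\frac12)$. We claim that $W'\le-c(\varepsilon_0)<0$ whenever $s\ge s_0+1$ and $\varepsilon_0\le W\le1-y_0/2$.

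Choose $R$ such that $H_\tau(x,\cdot)$ has mass at most $\min(\varepsilon_0,y_0)/8$ outside $\{\rho(x,\cdot)\le R\tau\}$. On this ball, $\sup w\ge\varepsilon_0/2$ and $\inf w\le1-y_0/4$. The ball is connected, so it contains a point where $w\in[\varepsilon_0/2,1-y_0/4]$. By Lemma \ref{A3}, $w(1-w)\ge c$ on a ball of radius $c\tau^{1/\beta}$ around this point. The lower bound in \eqref{HK} and doubling give $P_\tau[w(1-w)_+](x)\ge c$. The claim follows for large $s_0$.

Since $W'\le C/s_0$ at all times, we have $W(s_*+1)\le1-y_0/2$. By the claim, $W\le\varepsilon_0$ for all $s\ge s_*+C(\varepsilon_0)$.

\medskip
\emph{Step 3: Decay.} Since $W'\ge-\nu W$, we have $W(\tau')\le(\tau'/\tau)^\nu W(\tau)$ for $\tau'\ge\tau$. Put $Z=W+e^{-\nu(s-s_0)}$. Lemma \ref{A4}(iii) with $f=w$ gives $\|w\|_{x,\tau}\le CZ$. Consequently
\[
Z'=-\nu Z+\nu P_\tau(w^p)(x)\le-\nu Z+C_2Z^p,
\]
where $C_2$ does not depend on $\varepsilon_0$. Choose $\varepsilon_0$ so that $C_2(2\varepsilon_0)^{p-1}\le\nu/2$. By Step 2, $Z\le2\varepsilon_0$ at some time $s_*+C$. From then on $Z$ decays exponentially, so $Z^{p-1}$ is integrable, and $Z\le Ce^{-\nu(s-s_*)}$. Thus $w(x,\tau)\le C(\tau/\tau_*)^\nu$ for $\tau\le\tau_*$, which completes (ii).

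If $\tau_*(x)=0$, then $x$ is a blowup point by (ii). If $\tau_*(x)>0$, then $Y(x,s)\to1$, so $Y(x,s)>y_0$ for some $s$. By continuity, $\tau_*$ is bounded below near $x$, and $u$ is bounded near $x$ by (ii). This proves (iii). \qed

\medskip
\noindent\textbf{Part 3: Proof of Proposition \ref{P4}.}
We reduce the problem to an inequality for $B$ alone, in the spirit of \cite{FK,MZ98a}. By Lemma \ref{A3}, $b$ is bounded on $X\times[0,T)$, and so $n$ is bounded. Put
\[
D(s)=\sup_y\frac{|b(y,\tau)-B(s)|}{\omega_\tau(a,y)^{2k}} .
\]

\emph{Step 1: The mean and the oscillation of $b$.} The source $F=Q'(q)(q-b)$ in \eqref{sys} satisfies $|F|\le Cmn\,\omega_\tau(a,\cdot)^{2k}$, and
\[
b(\tau)=P_{T-\tau}b(T)-\int_\tau^TP_{\tau'-\tau}F(\tau')\,\frac{d\tau'}{\tau'} .
\]
Apply $P_\tau$ at the point $a$, subtract, and use Lemma \ref{A2}. Together with \eqref{Yint}, this gives
\begin{gather}
|B'|\le Cmn,\qquad Y(a,s)\le C\int_s^\infty e^{s-s'}m^2\,ds',\label{B}\\
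D(s)\le Ce^{-\alpha(s-s_0)}n(s_0)+C\int_{s_0}^se^{-\alpha(s-s')}mn\,ds'.\label{D}
\end{gather}
Since $B=-\tau LP_\tau q(a)-P_\tau Q(q)(a)$, estimates \eqref{K2} and \eqref{small} also give $|B|\le Cm\le C/s$.

\medskip
\emph{Step 2: Positivity controls $q$.} Let $\Lambda$ be as in Lemma \ref{A4}, and let $\rho(a,y)\le\Lambda\tau$. By \eqref{K1},
\[
P_r(b+Q(q))(y)=B+O(D+m^2)\qquad(0\le r\le3\tau).
\]
Recall that $\tau Lq=-(b+Q(q))$ and $Y=-P_\tau q$. We integrate $\partial_rP_r=P_rL$, at fixed $\tau$, and obtain for $0\le r\le2\tau$
\begin{equation}\label{local}
\begin{gathered}
\tau LY(y)=B+O(D+m^2),\qquad q(y)=-Y(y)+B+O(D+m^2),\\
P_rY(y)=Y(y)+\frac r\tau B+O(D+m^2).
\end{gathered}
\end{equation}
Because $Y\ge0$, the Harnack inequality \eqref{K3} gives $P_\tau Y(y)\le CP_{2\tau}Y(a)$. With \eqref{local}, this bounds $Y(y)$, and then $|q(y)|$, by $C(|B|+D+Y(a)+m^2)$. The same bound holds for $|b(y)|$. Lemma \ref{A4}(ii) now yields
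\begin{equation}\label{n}
n(s)\le\max\big\{\Lambda^{-1}n(s-\ln\Lambda),\ C\big(|B(s)|+D(s)+Y(a,s)+m(s)^2\big)\big\}
\end{equation}
for $s\ge s_0+\ln\Lambda$. For smaller $s$, Lemma \ref{A4}(i) gives $n(s)\le Cn(s_0)$.

\medskip
\emph{Step 3: Reduction to $B$.} Define
\[
\bar n(s)=\sup_{s'\ge s_0}e^{-\lambda|s-s'|}n(s')<\infty,\qquad E(s)=n(s_0)e^{-\lambda(s-s_0)} .
\]
Note that $\bar n(s')\le e^{\lambda|s-s'|}\bar n(s)$. Since $m\le\min(n,C/s_0)$ and $\lambda=\alpha/2\le\frac12$, estimates \eqref{B} and \eqref{D} give
\[
D(s')+Y(a,s')+m(s')^2\le CE(s')+\frac C{s_0}\bar n(s'),\qquad|B(s')-B(s)|\le\frac C{s_0}e^{\lambda|s-s'|}\bar n(s).
\]
Write \eqref{n} at time $s'$, multiply by $e^{-\lambda|s-s'|}$, and take the supremum over $s'$. We get
\[
\bar n(s)\le\max\Big\{\Lambda^{\lambda-1}\bar n(s),\ C\Big(|B(s)|+E(s)+\frac{\bar n(s)}{s_0}\Big)\Big\}.
\]
For large $s_0$, this and \eqref{B} imply
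\begin{equation}\label{closed}
n\le C(|B|+E),\qquad|B'|\le C_3(B^2+E^2).
\end{equation}

\medskip
\emph{Step 4: Conclusion.} If $n(s_0)=0$, then $n\equiv0$ by Lemma \ref{A4}(i), so we assume $n(s_0)>0$. Suppose that $|B(s_1)|\ge\kappa E(s_1)$ at some time $s_1$ which is large in terms of $K$ and $\kappa$. As long as $|B|\ge\kappa E$, we have
\[
|B'|\le C_3(1+\kappa^{-2})B^2\le\frac{C(1+\kappa^{-2})}{s_1}|B|\le\frac\lambda2|B| .
\]
Therefore $|B|/E$ increases exponentially on $[s_1,\infty)$. For large $s$ we then have $|(1/B)'|\le2C_3$, and so $|B|\ge c/s$.

For large $s$, we also have $n\le C/s$ by \eqref{closed}, and hence $D+Y(a)+m^2=O(s^{-2})$ by \eqref{D} and \eqref{small}. By \eqref{local}, $0\le P_\tau Y(a)=B+O(s^{-2})$, so $B$ is positive. The remaining estimates in \eqref{neutral} follow from \eqref{local}. The choice $s_1=s_0$ proves the last assertion of the proposition.

In general, we take $\kappa=1$. If there is no such $s_1$, then $|B|\le E$ for all large $s$, and \eqref{closed} gives $m\le n=O(e^{-\lambda s})$. \qed

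\appendix
\section{Some heat kernel estimates}

\begin{lemma}\label{A1}
For bounded $f$, we have $|tLP_tf(x)|\le C\big(P_t(f^2)(x)\big)^{1/2}$.
\end{lemma}

\begin{proof}
We use Glaeser's inequality for nonnegative functions. Fix $x$ and $y$, and put $\phi(r)=H_r(x,y)\ge0$. For a suitable $G=CG^c_t(x,y)$, we have $\phi\le G$ and $|\phi''|\le G/t^2$ on $[t/2,3t/2]$. Hence
\[
0\le\phi(t\pm r)\le\phi(t)\pm r\phi'(t)+r^2G/t^2\qquad(0\le r\le t/2).
\]
The choice $r=\frac t2(\phi(t)/G)^{1/2}$ gives $|t\phi'(t)|\le C(\phi(t)G)^{1/2}$. We conclude by the Cauchy--Schwarz inequality in $y$, since $\int G\,d\mu(y)\le C$.
\end{proof}

\begin{lemma}\label{A2}
If $f$ is bounded, $|f|\le\omega_{\tau'}(a,\cdot)^{2k}$ and $\tau\le\tau'$, then
\[
|P_{\tau'-\tau}f(y)-P_{\tau'}f(a)|\le C(\tau/\tau')^\alpha\,\omega_\tau(a,y)^{2k}.
\]
\end{lemma}

\begin{proof}
Put $r=\tau+\rho(a,y)=\tau\omega_\tau(a,y)$. If $r\le\tau'/2$, the left side is at most $C(r/\tau')^\alpha$, by \eqref{K2} and \eqref{K4}. Otherwise it is at most $C(r/\tau')^{2k}$, by \eqref{K1}. Since $\alpha\le2k$, both bounds imply the claim.
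\end{proof}

\begin{lemma}\label{A3}
Assume that $0\le w\le K$ on $X\times[0,T)$. For $s\ge s_0+1$ and $t\le t'\le t+\tau/2$,
\begin{gather*}
|\tau w_t|+|\tau Lw|\le C,\qquad\tau\|w_t(t')-w_t(t)\|_\infty\le C\Big(\frac{t'-t}\tau\Big)^{1/2},\\
|w(x,t)-w(y,t)|\le C\Big(\frac{\rho(x,y)}\tau\Big)^{\alpha/2}.
\end{gather*}
\end{lemma}

\begin{proof}
Rescale time by $\tau$, which preserves the bound $\|tLP_t\|\le C$. On a time interval of fixed length around $t$, the equation $w_t=Lw+g(w)/\tau$ then has a bounded source. For an analytic semigroup, a bounded source gives a solution which is $C^{1/2}$ in time, and a $C^{1/2}$ source gives a $C^{3/2}$ solution, away from the initial time \cite[Chapter 4]{Lu}. Since $g$ is Lipschitz on $[0,K]$, this proves the first two estimates. For the third, we may assume that $\rho(x,y)\le\tau$. We use $|P_rw-w|\le Cr/\tau$ and \eqref{K4}, with $r=(\tau\rho(x,y))^{1/2}$.
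\end{proof}

\begin{lemma}\label{A4}
There is $\Lambda\ge2$ such that every bounded $f\ge0$ satisfying \eqref{lin} has the following properties, for all $x\in X$.
\begin{itemize}
\item[(i)] If $\tau\le\tau'\le T$, then $\|f\|_{x,\tau}\le C(\tau'/\tau)^j\|f\|_{x,\tau'}$.
\item[(ii)] If $\Lambda\tau\le T$, then $\|f\|_{x,\tau}\le\max\big\{\Lambda^{-\gamma}\|f\|_{x,\Lambda\tau},\ \sup_{\rho(x,y)\le\Lambda\tau}f(y,\tau)\big\}$.
\item[(iii)] $\|f\|_{x,\tau}\le C\sup_{\tau\le\tau'\le T}(\tau/\tau')^\gamma P_{\tau'}f(\tau')(x)+C(\tau/T)^\gamma\|f\|_{x,T}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{lin} and \eqref{K1},
\[
f(y,\tau)\le C(\tau'/\tau)^j\|f\|_{x,\tau'}\,\omega_{\tau'}(x,y)^k,
\]
which gives (i). If $\tau'=\Lambda\tau\le\rho(x,y)$, then $\omega_{\tau'}(x,y)\le2\omega_\tau(x,y)/\Lambda$. Since $j-k=-\gamma-1$, item (ii) follows for large $\Lambda$. For $\rho(x,y)\le\Lambda\tau$, estimates \eqref{lin} and \eqref{K3} give
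\[
f(y,\tau)\le2^jP_\tau f(2\tau)(y)\le CP_{2\tau}f(2\tau)(x).
\]
We iterate (ii) until the time variable exceeds $T/\Lambda$, and then apply (i). This proves (iii).
\end{proof}

\end{document}
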